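\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\BA{\mathbb{A}}
\newcommand\CK{\mathcal{K}}
\newcommand\CN{\mathcal{N}}
\newcommand\CX{\mathcal{X}}
\newcommand\CI{\mathcal{I}}
\newcommand\one{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Weighted control of the disc multiplier]{Crossed Kakeya averages and weighted control of the disc multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the disc multiplier is controlled, in weak $L^2$ and for arbitrary weights, by finitely many iterates of a variant of the universal maximal function in which pairs of crossing rectangles are allowed. The inequality holds with every exponent $s>1$ in Stein's formulation, and involves no smoothing of the multiplier and no loss in the scale. Recent counterexamples to the Mizohata--Takeuchi conjecture show that it is false without iteration. The proof rests on a monotonicity formula for a concave functional of the Gaussian wave packet transform.
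\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about a singular operator can often be stored in a single weighted inequality, in which the cancellation has been traded for a positive maximal function acting on the weight. For a Calder\'on--Zygmund operator $T$, the model is the inequality of C\'ordoba and Fefferman \cite{CF},
\[
\int|Tf|^2w\lesssim\int|f|^2(Mw^s)^{1/s},\qquad s>1,
\]
where $M$ is the Hardy--Littlewood maximal operator.\footnote{We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The constant may depend on fixed exponents and on the parameters $k,N,R$ below, but never on functions, weights, sets or scales.} Beltran and Bennett \cite{BB} found inequalities of this kind for a large family of oscillatory operators, including convolution with $e^{i|x|^a}|x|^{-b}$ for $a\neq1$. The case $a=1$ contains the disc multiplier
\[
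\widehat{Sf}=\one_{\{|\xi|\le1\}}\widehat f,\qquad f\in L^2(\R^2),
\]
which is unbounded on $L^p$ for $p\ne2$ \cite{Fef}. Stein \cite{Stein} (see also C\'ordoba \cite{Cor}) proposed that $S$ should be controlled by a maximal operator of the type
\[
\CN w(z)=\sup_{R\ni z}\frac1{|R|}\int_Rw,
\]
the supremum being over all rectangles.

For $S$ itself, the positive results that we know of concern radial weights; see Hirschman \cite{Hir} and Carbery, Romera and Soria \cite{CRS}. The inequalities for general weights in \cite{Car,Christ,CS,LRS} concern smoother multipliers, and those in \cite{CIW} for the extension operator lose a power of the scale; see also \cite{BCSV}. In the opposite direction, Cairo \cite{Cairo} disproved the closely related Mizohata--Takeuchi conjecture, and Cairo, Gottlieb Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{CGKOZZ} showed that for the circle it fails by a power of the scale.

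Our purpose is to show that geometric control of $S$ survives these counterexamples. Define the \emph{crossed maximal function}
\[
\CK w(z)=\sup\ \min\Big\{\frac1{|R_1|}\int_{R_1}w,\ \frac1{|R_2|}\int_{R_2}w\Big\},
\]
where the supremum is over all pairs of concentric open rectangles such that $z$ lies in the convex hull of $R_1\cup R_2$. Let $\CK^k$ denote its $k$-fold composition.

\begin{theorem}\label{main}
For every $s>1$ there is an integer $k=O(s/(s-1))$ such that
\begin{equation}\label{mainineq}
w(\{|Sf|>\lambda\})\lesssim\lambda^{-2}\int_{\R^2}|f|^2(\CK^kw^s)^{1/s}
\end{equation}
for all weights $w$, all $f\in L^2$ and all $\lambda>0$.
\end{theorem}

The operator $\CK$ lies between those of the Stein and Mizohata--Takeuchi conjectures:
\begin{equation}\label{between}
\CN w\le\CK w\lesssim\CX w,\qquad\text{where}\quad \CX w(z)=\sup_{B\ni z}\ \sup_{\ell}\frac1{r(B)}\int_{\ell\cap B}w,
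\end{equation}
and $B$, $\ell$ range over discs and lines. On radial weights $\CK w\lesssim\CN^2w$. For $k=1$ and $s$ near $1$, the examples of \cite{CGKOZZ} contradict \eqref{mainineq} for each of these three operators (see Section \ref{sec:final}), so some iteration is necessary. For a single weight the iteration disappears.

\begin{corollary}\label{oneweight}
If $\CK w\lesssim w$ almost everywhere, then the Fourier projections onto discs are uniformly bounded from $L^2(w)$ to $L^{2,\infty}(w)$. This holds in particular if $w$ satisfies the Mizohata--Takeuchi condition $\CX w\lesssim w$ at all scales.
\end{corollary}

Theorem \ref{main} is a consequence of the following statement about sets. Testing on one wave packet shows that no exponent $\gamma>1$ is possible.

\begin{theorem}\label{sets}
For every $0\le\gamma<1$ there is $k=O(1/(1-\gamma))$ with the following property. If $E\subset\R^2$ is measurable and $f\in L^2$ vanishes on $\{\CK^k\one_E>\alpha\}$, then
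\[
\|Sf\|_{L^{2,\infty}(E)}^2\lesssim\alpha^\gamma\|f\|_2^2.
\]
\end{theorem}

These results fall short of Stein's conjecture in two respects. They are of weak type. Also, $\CK$ is strictly larger than $\CN$: two thin crossing tubes generate their whole convex hull. Thus $\CK$ does not share the $L^p$ bounds of the Kakeya maximal function, and \eqref{mainineq} does not imply the Bochner--Riesz theorem. Crossing is used only in the proof of \eqref{cross} below. We do not know whether it can be avoided.

The proof improves the exponent $\gamma$ step by step. On a superlevel set of $\CK^k\one_E$ we expand the wave in local Fourier series. The small coefficients carry no more energy than geometric optics predicts, because the interference patterns of waves in different directions are almost orthogonal. This is the idea behind the planar $L^4$ theory \cite{Cor} and the high--low method of Guth, Maldague and Wang \cite{GMW}. The difficulty is that interference takes place on an unbounded number of scales, so that no loss per scale can be tolerated. We therefore use an exact monotonicity formula, in the spirit of the heat-flow method of \cite{BCT}, which relies on a logarithmic identity for Gaussian transforms of the kind used by Carlen \cite{Carlen}. The large coefficients are handled by a greedy selection of tubes, related to the energy lemma of Lacey and Thiele \cite{LT}. The division into two cases resembles the broad--narrow method of \cite{BG}.

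\subsubsection*{Structure of the paper} Section \ref{sec:packets} introduces wave packets adapted to an open set. Section \ref{sec:gauss} contains the estimates for the Gaussian transform, and Section \ref{sec:boot} the improvement of the exponent. The results stated above are deduced in Section \ref{sec:final}.

\section{The Whitney wave packet decomposition}\label{sec:packets}

We write $z=(x,t)$, and call the $x$-direction \emph{horizontal}. Fix $p\in C^\infty(\R)$ with $p(\xi)=\sqrt{1-\xi^2}$ for $|\xi|\le1/2$, with $-p''\sim1$, and with bounded derivatives of all higher orders. Put $v=-p'$, and let $P$ be the Fourier multiplier with symbol $P(\zeta,\tau)=\tau-p(\zeta)$.

Given a direction $\xi\in\R$ and a width $W$, let
\[
X=W\partial_x,\qquad D=W^2(\partial_t+v(\xi)\partial_x),\qquad L=D+\tfrac i2p''(\xi)X^2.
\]
When these are applied to a wave $h$, they act on $e^{-i(\xi x+p(\xi)t)}h$. Their symbols are then $ia$, $ib$ and $i\ell$, where $a=W(\zeta-\xi)$, and by Taylor's theorem
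\begin{equation}\label{symbols}
|b-W^2P|\lesssim a^2,\qquad|\ell-W^2P|\lesssim W^{-1}|a|^3.
\end{equation}

\subsection{Tubes and packets}
Let
\[
T(z,\xi,W)=\{(x',t'):|t'-t|<W^2,\ |x'-x-v(\xi)(t'-t)|<W\}.
\]
A \emph{lattice tube} is $T=T(z_T,\xi_T,C_0W_T)$, where $W_T\ge1$ is dyadic, $\xi_T\in W_T^{-1}\Z$, the centre $z_T$ lies in the lattice generated by $(W_T,0)$ and $W_T^2(v(\xi_T),1)$, and $C_0$ is a large constant. For each width and direction, fix a smooth partition of unity $\{\chi_T\}$ with $\chi_T$ supported in $T(z_T,\xi_T,2W_T)$. Put
\[
\omega_T(z)=\Big(1+\frac{|t-t_T|}{W_T^2}+\frac{|x-x_T-v(\xi_T)(t-t_T)|}{W_T}\Big)^{-10}.
\]

A \emph{packet} on $T$, of order $N$ and size $c_T$, is a function $f_T$ supported in $T$ with $|X^jD^{j'}f_T|\le c_T$ for $j+j'\le N$. For a finite sum of packets $F=\sum f_T$ we write
\[
\|F\|_*^2=\sum c_T^2|T|,\qquad g(F)^2=\sum c_T^2\omega_T,\qquad F_W=\sum_{W_T\ge W}f_T.
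\]
For any function $h$, let $a_T(h)=\sup|T|^{-1}|\langle h,\varphi\rangle|$, the supremum being over packets $\varphi$ on $T$ of size one and of a fixed large order. The letter $A$ denotes an exponent which can be made as large as we wish by taking the orders large; it may change from line to line. If $W_T\le W_{T'}$, integration by parts gives, for each $t$,
\begin{equation}\label{pair}
\Big|\int f_T\overline{f_{T'}}\,dx\Big|\lesssim c_Tc_{T'}W_T(1+W_T|\xi_T-\xi_{T'}|)^{-A}.
\end{equation}

For a bounded open set $\Omega$, let $W_\Omega(z,\xi)=\sup\{W:T(z,\xi,W)\subset\Omega\}$. Elementary inclusions between tubes show that
\begin{gather}
W_\Omega(z',\xi)\sim W_\Omega(z,\xi)\quad\text{if }z'\in T(z,\xi,cW_\Omega(z,\xi)),\label{W1}\\
W_\Omega(z,\xi)\lesssim W_\Omega(z,\xi')\big(1+W_\Omega(z,\xi')|\xi-\xi'|\big).\label{W2}
\end{gather}
A lattice tube is a \emph{Whitney tube} of $\Omega$ if $A_1W_T\le W_\Omega(z_T,\xi_T)\le A_2W_T$. The constants $A_1<A_2$ are fixed in the proof of Lemma \ref{reexpand}, where $A_1$ may be taken as large as we like. A \emph{Whitney sum} is a finite sum of packets on distinct Whitney tubes.

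\begin{lemma}\label{basic}
\begin{enumerate}
\item Suppose that two Whitney tubes $T,T'$ with $W_T\le W_{T'}$ come within horizontal distance $dW_T$ of each other at time $t$, and that $|\xi_T-\xi_{T'}|\le d/W_T$, where $d\ge1$. Then $W_{T'}\lesssim dW_T$. Given $t$ and either tube, there are $O(d^C)$ choices for the other. In particular, for all $z$ and $\xi$,
\begin{equation}\label{count}
\sum_{\text{Whitney }T\ni z}(1+W_T|\xi-\xi_T|)^{-A}\lesssim1.
\end{equation}
\item For a Whitney sum, $\int|F|^2dx\lesssim\int\sum c_T^2\one_T\,dx$ for each $t$. Hence $\|F\|_2\lesssim\|F\|_*$, and $\sum_{\text{Whitney }T}a_T(h)^2|T|\lesssim\|h\|_2^2$.
\item For any sum of packets on distinct lattice tubes, any dyadic $\Gamma\ge1$, and $j\ge1$ small compared with the order,
\begin{equation}\label{offshell}
\sum_{W\text{ dyadic}}\|(W^2P)^jF_{\Gamma W}\|_2^2\lesssim\Gamma^{-4}\|F\|_*^2.
\end{equation}
If all $|\xi_T|\le R$ and all $W_T\gtrsim r$, then the part of $F$ with horizontal frequencies $|\zeta|>R+\frac14$ has $L^2$ norm $O(r^{-2}\|F\|_*)$.
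\end{enumerate}
\end{lemma}

\begin{proof}
In (1), either $dW_T\gtrsim W_{T'}$, or \eqref{W1} gives $W_\Omega(z,\xi_{T'})\sim W_{T'}$ at a point $z\in T$, and \eqref{W2} applies. The counting statements follow. Part (2) follows from (1), \eqref{pair}, Schur's test and duality.

For (3), consider the packets of one width $W'$. Those with a given direction have bounded overlap, so their sum has $N$ derivatives $X,D$ in $L^2$. By \eqref{symbols} and the Cauchy--Schwarz inequality over directions on the Fourier side, $(W'^2P)^j$ applied to the whole sum is bounded in $L^2$ by its $*$-norm. Likewise its part with $|\zeta|>R+\frac14$ is bounded by $W'^{-A}$ times this norm. Now sum over $W'$ by Minkowski's inequality.
\end{proof}

For intersecting lattice tubes put
\[
\kappa(T,T')=\min\Big\{\frac{W_T}{W_{T'}},\Big(\frac{W_{T'}}{W_T}\Big)^{10}\Big\}(1+W_T|\xi_T-\xi_{T'}|)^{-10},
\]
and put $\kappa=0$ for disjoint ones. Then
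\begin{equation}\label{schur}
\sum_T|T|\Big(\sum_{T'}\kappa(T,T')c_{T'}\Big)^2\lesssim\sum_{T'}c_{T'}^2|T'|.
\end{equation}
Indeed, restrict to $W_{T'}=2^mW_T$. If $m\ge0$, then $\sum_{T'}\kappa\lesssim1$ and $\sum_T\kappa|T|\lesssim2^{-m}|T'|$, so Schur's test gains $2^{-m/2}$. If $m<0$ it gains at least $2^m$.

\subsection{Re-expanding a wave on a smaller set}

\begin{lemma}\label{reexpand}
Let $r$ be large and let $E\subset\Omega$ satisfy $W_\Omega(z,\xi)\ge r$ for $z\in E$ and $|\xi|\le R+3$. Let $\TT$ be the set of Whitney tubes of $\Omega$ which meet $E$ and have $|\xi_T|\le R+2$. There are linear operators $\Pi_T$, $T\in\TT$, such that $\Pi_Th$ is a packet on $T$ of any prescribed order and of size $O(a_T(h))$, with the following property.

Let $F=\sum f_{T'}$ be a sum of packets of sufficiently high order on distinct lattice tubes, with $|\xi_{T'}|\le R$, $W_{T'}\gtrsim r$ and $\|F\|_*+\sup_W\|F_W\|_2\lesssim1$. Suppose that, for some dyadic $\Gamma\ge1$,
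\begin{equation}\label{shallow}
W_\Omega(z,\xi_{T'})\lesssim\Gamma^{-5/4}W_{T'}\qquad(z\in T').
\end{equation}
Then on $E$ we have $F=\sum_{T\in\TT}\Pi_TF+F^\flat+e$, where $F^\flat$ is a Whitney sum over $\TT$ of the prescribed order, $\|F^\flat\|_*\lesssim\Gamma^{-2}+r^{-1}$ and $\|e\|_{L^2(E)}\lesssim r^{-2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a horizontal expansion.} Take $\eta,\theta\in C_c^\infty(-1,1)$ with $\sum_n\eta(\cdot-n)=1$ and with $\theta=1$ near $0$. For a large constant $A_*$ and dyadic $W$, let $\chi_W(z,\xi)$ be the sum of $\chi_T(z)\eta(W(\xi-\xi_T))$ over the lattice tubes of width $W$ with $W_\Omega(z_T,\xi_T)\ge A_*W$. Define
\[
H_Wh(z)=\frac1{2\pi}\iint\chi_W(z,\xi)\theta(y/W)e^{i\xi y}h(x-y,t)\,dy\,d\xi.
\]
This vanishes for large $W$. For $u\in C_c^\infty(\R)$ write $u_{\xi,W}(y)=W^{-1}u(y/W)e^{i\xi y}$. In $H_W-H_{2W}$, integrate by parts in $\xi$ in the term containing $\theta(y/W)-\theta(y/2W)$. This expresses $(H_W-H_{2W})h$ as a sum of two terms of the form
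\begin{equation}\label{term}
\int m(z,\xi)\,(u_{\xi,W}*h)(z)\,W\,d\xi,
\end{equation}
where the convolution is horizontal and $m$ is $\chi_W-\chi_{2W}$ or $W^{-1}\partial_\xi\chi_W$.

By \eqref{W1} and \eqref{W2}, $m$ is supported where $W_\Omega(z,\xi)\sim W$, and the lower bound in this relation tends to infinity with $A_*$. Split $m$ by the partition $\chi_T(z)\eta(W(\xi-\xi_T))$. For suitable $A_1,A_2$ only Whitney tubes occur, and $H_W-H_{2W}=\sum_{W_T=W}\Pi^0_T$.

Choose $W_1\sim r$ such that $\chi_{W_1}(z,\xi)=1$ for $z\in E$ and $|\xi|\le R+2$. We may assume that all tubes in $\TT$ which occur have $W_T\ge W_1$. Let $e=F-\sum_{T\in\TT}\Pi_T^0F$. On $E$, the function $e$ is a sum over $W\ge W_1$ of terms \eqref{term} with $h=F$ and with $m$ bounded and supported in $|\xi|\ge R+1$. Composed with a smooth cutoff to $|\zeta|\le R+\frac12$, each such term has a kernel which is $O(W^{-A}(1+|y|)^{-2})$. On the remaining frequencies we use Lemma \ref{basic}(3), together with the $L^2$-boundedness of $\sum\Pi_T^0$, which follows from Lemma \ref{basic}(2) and its dual at fixed time. Hence $\|e\|_{L^2(E)}\lesssim r^{-2}$.

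\emph{Step 2: averaging in time.} In the rescaled coordinates $(y,s)$ of the tube, $L=\partial_s+\frac i2p''(\xi)\partial_y^2$. Let $\psi$ be the solution of $L\psi=0$ for $s>0$ with initial datum $u$, extended by zero to $s<0$, and multiplied by a smooth compactly supported cutoff equal to $1$ near $\operatorname{supp}u\times\{0\}$. Before it is cut off, this function is smooth away from $\operatorname{supp}u\times\{0\}$. Therefore $u(y)\delta(s)=\varphi+L\psi$ with $\varphi\in C_c^\infty$, and $\psi$ has bounded $y$-derivatives of all orders. Undoing the rescaling,
\[
u_{\xi,W}*h=\varphi_{\xi,W}*h+\psi_{\xi,W}*Lh.
\]
Inserted in $\Pi_T^0$, the first term defines $\Pi_T$, and the second defines the packet of $F^\flat$ on $T$.

\emph{Step 3: the size of $F^\flat$.} For $W_T=W$, split $F=F_{\Gamma W}+(F-F_{\Gamma W})$. By the Sobolev embedding, Plancherel's theorem and \eqref{symbols}, the first parts contribute to $\|F^\flat\|_*^2$ at most a multiple of
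\[
\sum_{W\ge W_1}\Big(\sum_{1\le j\le C}\|(W^2P)^jF_{\Gamma W}\|_2^2+W^{-2}\|F_{\Gamma W}\|_2^2\Big)\lesssim\Gamma^{-4}+r^{-2}.
\]

Now let $T'$ meet $T$, with $W_{T'}<\Gamma W$, and put $d=1+\min(W,W_{T'})|\xi_T-\xi_{T'}|$. Let the derivatives fall on $f_{T'}$ and integrate by parts horizontally. The contribution of $f_{T'}$ to the size is then
\[
\lesssim c_{T'}d^{-A}\big(\Gamma(1+W/W_{T'})(1+W|\xi_T-\xi_{T'}|)\big)^C.
\]
By \eqref{W2} and \eqref{shallow}, $W\lesssim\Gamma^{-5/4}W_{T'}d$. Hence $d\gtrsim\Gamma^{1/4}+W/W_{T'}$ and $1+W|\xi_T-\xi_{T'}|\lesssim d^2$. The contribution is therefore $O(\Gamma^{-2}\kappa(T,T')c_{T'})$, and \eqref{schur} completes the proof.
\end{proof}

\section{Estimates for the Gaussian transform}\label{sec:gauss}

Throughout this section $F$ is a Whitney sum for $\Omega$, of high order, with $\|F\|_*=1$. Let $G_W(x)=(2\pi W^2)^{-1/2}e^{-x^2/2W^2}$. For real $W\ge1$ put
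\[
U(z,\xi,W)=\int_\R F_W(y,t)e^{-i(\xi y+p(\xi)t)}G_W(x-y)\,dy.
\]

\subsection{Large values}

\begin{lemma}\label{atoms}
For each $\beta>0$ there are a finite family $\BA$ of lattice tubes, possibly with repetitions, and numbers $d_T>0$, such that $\sum_{\BA}d_T|T|\lesssim\beta^{-1/2}$ and
\[
|U(z,\xi,W)|\lesssim\beta^{1/2}+\sum_{T\in\BA,\ W_T\ge W}d_T\,\omega_T(z)(1+W|\xi-\xi_T|)^{-A}.
\]
\end{lemma}

\begin{proof}
Let $W_0$ be dyadic and $W_0/2<W\le W_0$, so that $F_W=F_{W_0}$. Write $U=U_0+U_1$, where $U_0$ is the transform of $\theta(W_0^2P)F_{W_0}$. The kernel defining $U_0$ is a Schwartz function in the rescaled tube coordinates. Hence
\[
|U_0|\lesssim\sum_T\omega_T(z)^Aa_T(F_{W_0}),
\]
where $T$ runs over the lattice tubes of width $W_0$ with direction nearest to $\xi$. Let $e_T$ be the supremum of $|U_1|$ over $z\in T$, $|\xi-\xi_T|\le1/W_T$ and $W_T/2<W\le W_T$. The Sobolev embedding, Plancherel's theorem and \eqref{offshell} give $\sum e_T^2|T|\lesssim1$, where the sum is over all lattice tubes.

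Next we claim that
\[
a_T(F_{W_T})\le a_T(F)+e_T',\qquad e_T'=C\sum_{T'}\kappa(T,T')c_{T'}.
\]
If $W_\Omega(z_T,\xi_T)\ge A_1W_T$, then \eqref{W2} gives $W_T\lesssim W_{T'}(1+W_{T'}|\xi_T-\xi_{T'}|)$ for each narrower packet meeting $T$. By \eqref{pair}, $a_T(F-F_{W_T})\le e_T'$. Otherwise, \eqref{W2} gives $W_{T'}\lesssim W_T(1+W_T|\xi_T-\xi_{T'}|)$ for each packet of $F_{W_T}$ meeting $T$, and $a_T(F_{W_T})\le e_T'$. This proves the claim, and $\sum e_T'^2|T|\lesssim1$ by \eqref{schur}. Put into $\BA$ all tubes with $e_T+e_T'\ge\beta^{1/2}$, taking $d_T=e_T+e_T'$.

It remains to treat $a_T(F)$. Start with $h=F$, and run through the dyadic widths $W$ in decreasing order, beginning with the largest width occurring in $F$. As long as $a_T(h)>\beta^{1/2}$ for some $T$ of width $W$, choose a test packet $\varphi$ on $T$ such that $c=|T|^{-1}\langle h,\varphi\rangle$ satisfies $|c|>\beta^{1/2}$. Replace $h$ by $h-c_0c\varphi$, where $c_0$ is a small constant, and add $T$ to $\BA$ with $d_T=|c|$. Each step decreases $\|h\|_2^2$ by $\gtrsim d_T^2|T|$. So the process stops, with $\sum d_T^2|T|\lesssim1$.

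After the width $W$ has been treated, \eqref{pair} shows that every $T'$ of that width satisfies
\[
a_{T'}(F)\le\beta^{1/2}+C\sum_{\substack{T\in\BA,\ W_T\ge W\\T\cap T'\ne\emptyset}}d_T(1+W|\xi_T-\xi_{T'}|)^{-A}.
\]
Summing against $\omega_{T'}(z)^A$ gives the pointwise bound. Since each $d_T\ge\beta^{1/2}$, we also have $\sum d_T|T|\lesssim\beta^{-1/2}$.
\end{proof}

\subsection{Small values}
Let
\[
\rho=|U|^2,\qquad\phi(\rho)=2\beta\big(\sqrt{1+\rho/\beta}-1\big),\qquad Q_W(z)=\int_\R\phi(\rho)\,W\,d\xi.
\]
The function $\phi(\rho)$ is concave in $\rho$, convex in $U$, and $\gtrsim\min(\rho,\beta)$. The next estimate is the main analytic ingredient of the paper.

\begin{proposition}\label{light}
For each $t$, let $\CI(t)$ be a finite family of disjoint intervals of dyadic lengths at least $1$, depending measurably on $t$. Let $Z=\{(x,t):x\in\bigcup\CI(t)\}$, and suppose that $\beta|Z|\le1$. Then
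\[
\int_\R\sum_{I\in\CI(t)}\int_{10I}Q_{|I|}(x,t)\,dx\,dt\lesssim\int_Zg(F)^2+(\beta|Z|)^{1/4}.
\]
\end{proposition}

\begin{proof}
Write $Y=W^{-1}\partial_\xi$, $\nabla=(X,Y)$ and $d\nu=W\,d\xi\,dz\,dW/W$, where $W\ge1$. Put
\[
\psi=\phi-\rho\phi',\qquad h=2\phi'-\frac{\phi}{2\rho},\qquad\mu=\beta(1+\rho/\beta)^{1/2}.
\]
Direct calculation gives $\psi'=\rho|\phi''|$ and
\begin{equation}\label{calc}
|h|\lesssim\beta/\mu,\qquad|h'|\lesssim|\phi''|,\qquad\psi\lesssim\mu,\qquad h^2+(\psi/\rho)^2\lesssim\mu|\phi''|.
\end{equation}

\emph{Step 1: the monotonicity formula.} Between consecutive dyadic values of $W$, the function $F_W$ does not change, so $W\partial_WU=X^2U$. Also $YU=-iXU$, up to a purely imaginary multiple of $U$ coming from the phase. From the definition of $U$ one obtains
\[
Y\rho=2\operatorname{Im}(\overline UXU),\qquad W\partial_W\rho=\tfrac12(X^2-Y^2)\rho-\rho,\qquad(X^2+Y^2)\log\rho=-2,
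\]
the last away from the zeros of $U$. Since $\psi/\rho$ is a smooth function of $\rho$, the last identity implies that, everywhere,
\begin{equation}\label{div}
\nabla\cdot\big((\psi/\rho)\nabla\rho\big)=|\phi''||\nabla\rho|^2-2\psi.
\end{equation}
Differentiate $Q_W$, integrate by parts in $\xi$, and eliminate $\psi$ by \eqref{div}. The terms containing $(Y\rho)^2$ cancel, leaving
\begin{equation}\label{mono}
W\partial_WQ_W=\int_\R\Big(|\phi''|(X\rho)^2+X\big((h-\phi')X\rho\big)\Big)W\,d\xi.
\end{equation}

\emph{Step 2: the jumps.} At a dyadic $W$, the packets of width $W$ leave $F_W$. If $U^\sharp$ is their transform, then $Q_W$ jumps by at most $\Delta_W=C\int(|U|+|U^\sharp|)|U^\sharp|W\,d\xi$. A packet $f_T$ with $W_T\ge W$ contributes to $U$ at most $Cc_T(1+d)^{-A}$, where $d$ is the horizontal distance from $z$ to $T$ divided by $W$, plus $W|\xi-\xi_T|$. Expand $\Delta_W$ over pairs of packets and use Lemma \ref{basic}(1) with $c_Tc_{T'}\le c_T^2+c_{T'}^2$. We obtain, for every $b\ge0$,
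\begin{equation}\label{jumps}
\sum_W\int\Delta_W\,(G_W*b)\,dz\lesssim\int g(F)^2b.
\end{equation}
Since $Q_W=0$ for large $W$, integrating \eqref{mono} and taking $b=1$ in \eqref{jumps} gives
\begin{equation}\label{diss}
\int|\phi''|(X\rho)^2d\nu\lesssim1.
\end{equation}

Now let $b=\one_Z$. Let $b_W$ be the indicator of the part of $Z$ formed by the intervals of length at most $W$, and put $B=G_W*b_W$. Between dyadic values of $W$ we have $W\partial_WB=X^2B$. Hence, by \eqref{mono},
\[
W\partial_W\int Q_WB\,dz\ge-\iint h\,X\rho\,XB\,W\,d\xi\,dz.
\]
At each dyadic $W$, the function $B$ jumps upwards by $\sum_{|I|=W}G_W*\one_I$, and $G_W*\one_I\gtrsim\one_{10I}$. By \eqref{jumps}, the proposition therefore reduces to the estimate
\begin{equation}\label{flux}
\Big|\int h\,X\rho\,XB\,d\nu\Big|\lesssim(\beta|Z|)^{1/4}.
\end{equation}

\emph{Step 3: orthogonality of directions.} Define functions of $(z,\xi,W)$ by
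\[
r=(1-D^2)^{-1}XB,\qquad s=XDr,\qquad\Sigma^2=r^2+s^2+|\nabla s|^2.
\]
We claim that
\begin{equation}\label{J}
J:=\int\mu\,\Sigma^2d\nu\lesssim(\beta|Z|)^{1/2}.
\end{equation}

Each of $r,s,Xs,Ys$ is obtained from $b_W$ by a multiplier bounded by a multiple of
\[
|W\zeta|e^{-W^2\zeta^2/4}\big(1+W^2|\tau+v(\xi)\zeta|\big)^{-1}.
\]
Since $v'\sim1$, the square of this has integral $O(|W\zeta|e^{-W^2\zeta^2/2})$ with respect to $W\,d\xi$. Write $b_W=b-(b-b_W)$. By Plancherel's theorem, $b$ contributes $O(|Z|)$ to $\int\Sigma^2d\nu$. For $b'=b-b_W$, use $|W\zeta|e^{-W^2\zeta^2/2}\lesssim1-e^{-W|\zeta|}$. The contribution of $b'$ at fixed $t$ and $W$ is then at most a multiple of
\[
\iint|b'(x+y,t)-b'(x,t)|^2\frac{W\,dx\,dy}{W^2+y^2}\lesssim\sum_{|I|>W}W\Big(1+\log\frac{|I|}W\Big).
\]
Integrating in $dt\,dW/W$, we conclude that $\int\Sigma^2d\nu\lesssim|Z|$.

We also need a local estimate. For $j\ge1$ and each $t$, the measure $|X^jB|^2dx\,dW/W$ is a Carleson measure. For $G_W*b$ this is classical, and the remaining term $X^jG_W*b'$ is bounded both by a constant and by $C\sum_{|I|>W}e^{-\operatorname{dist}(x,\partial I)/W}$. Moreover, since $(1-D^2)^{-1}$ is convolution with $\frac12e^{-|\sigma|}$ along a line,
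\[
\Sigma(z,\xi,W)\lesssim\int_\R e^{-|\sigma|/2}\sum_{j=1}^3|X^jB|\big(z+\sigma W^2(v(\xi),1)\big)\,d\sigma.
\]
When $W\le W_T$, this translation changes $\omega_T$ by a factor which is $O((1+|\sigma|)^{10}(1+W|\xi-\xi_T|)^{10})$. Thus, for every lattice tube $T$,
\[
\int_{W\le W_T}\omega_T(z)(1+W|\xi-\xi_T|)^{-A}\,\Sigma^2d\nu\lesssim|T|.
\]
Finally, $\mu\le\beta+\beta^{1/2}|U|$. Applying Lemma \ref{atoms} with $\Gamma^2\beta$ in place of $\beta$, where $\Gamma\ge1$, we get $J\lesssim\Gamma\beta|Z|+\Gamma^{-1}$. The choice $\Gamma=(\beta|Z|)^{-1/2}$ proves \eqref{J}.

\emph{Step 4: proof of \eqref{flux}.} Since $XB=r-D^2r$, and since $hX\rho$ and $hD\rho$ are derivatives of the same function of $\rho$, integration by parts gives
\[
\int h\,X\rho\,XB\,d\nu=\int h\,X\rho\,r\,d\nu-\int h\,D\rho\,s\,d\nu.
\]
The first term is $O(J^{1/2})$ by \eqref{calc} and \eqref{diss}. For the second, write $q=p''(\xi)$. Then
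\[
D\rho=\tfrac q2XY\rho+2\operatorname{Re}(\overline U\,LU).
\]
By \eqref{symbols} and \eqref{offshell}, $\int|LU|^2d\nu\lesssim1$. As $|hU|\lesssim\beta^{1/2}$, the part containing $LU$ is $O(J^{1/2})$. The other part equals
\[
-\frac12\int X\rho\,\big(hY(qs)+qh'Y\rho\,s\big)\,d\nu.
\]
Here $|Yq|\lesssim1$, so the term containing $Y(qs)$ is again $O(J^{1/2})$. By \eqref{calc} and \eqref{diss}, the square of the last term is at most a multiple of $\int|\phi''||\nabla\rho|^2s^2d\nu$. Multiplying \eqref{div} by $s^2$ and integrating gives
\[
\int|\phi''||\nabla\rho|^2s^2d\nu=2\int\psi s^2d\nu-2\int\frac\psi\rho\,s\,\nabla s\cdot\nabla\rho\,d\nu.
\]
By \eqref{calc} and the Cauchy--Schwarz inequality, the left side is $O(J)$. Together with \eqref{J}, this proves \eqref{flux}.
\end{proof}

\section{Improving the exponent}\label{sec:boot}

In this section $E$ is a finite union of open unit discs, and $m_j=\CK^j\one_E$. These functions are lower semicontinuous, increase with $j$, and vanish at infinity. Every parallelogram lies in a concentric rectangle of comparable area. So, at the cost of a constant, we may use tubes in the definition of $\CK$.

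Let $\mathcal S(\gamma,k)$ be the following statement.
\begin{quote}
For every $R$ there is $N$ such that, for all $E$, all $0<\alpha\le1$, and every Whitney sum $F$ for $\{m_k>\alpha\}$ of order $N$ with all $|\xi_T|\le R$, we have $\|F\|_{L^{2,\infty}(E)}^2\lesssim\alpha^\gamma\|F\|_*^2$.
\end{quote}
By Lemma \ref{basic}(2), $\mathcal S(0,1)$ holds.

\begin{proposition}\label{boot}
If $0\le\gamma<1$ and $k\ge1$, then $\mathcal S(\gamma,k)$ implies $\mathcal S(\gamma+(1-\gamma)^2/11,\,k+2)$.
\end{proposition}

At each application, $1/(1-\gamma)$ increases by at least $1/11$. Thus $\mathcal S(\gamma,k)$ holds for every $\gamma<1$, with $k=O(1/(1-\gamma))$.

\begin{proof}
We may assume that $\alpha$ is small. Put $K=\alpha^{-(1-\gamma)/11}$ and
\[
\Omega_0=\{m_{k+2}>\alpha\},\qquad\Omega=\{m_k>K\alpha\},\qquad\Omega'=\{m_{k+1}>cK\alpha\},
\]
where $c$ is a small constant. Let $F$ be a Whitney sum for $\Omega_0$ of high order, with $\|F\|_*=1$, and let $\lambda>0$. It suffices to prove that
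\begin{equation}\label{goal}
\lambda^2|\{z\in E:|F(z)|>\lambda\}|\lesssim(K\alpha)^\gamma K^{-1}+K^{10}\alpha.
\end{equation}

\subsection*{The geometry}
Discard the packets which do not meet $E$. Every sufficiently large dilate of a tube of $F$ contains a point where $m_{k+2}\le\alpha$, so $m_{k+1}$ has average $O(\alpha)$ over it. Consequently
\begin{equation}\label{classical}
\int_{\Omega'}g(F)^2\lesssim K^{-1}.
\end{equation}

The area of $T(z,\xi,W)$ is $4W^3$. It follows that $W_\Omega\lesssim K^{-1/3}W_{\Omega_0}$. It also follows that $W_\Omega(z,\xi)\gtrsim(K\alpha)^{-1/3}$ for $z\in E$ and $|\xi|\le R+3$, and that the tubes of $F$ have widths $\gtrsim\alpha^{-1/3}$. So Lemma \ref{reexpand} applies, with $r\sim(K\alpha)^{-1/3}$ and $\Gamma\sim K^{4/15}$. On $E$ we obtain
\begin{equation}\label{expand}
F=\sum_{T\in\TT}\Pi_TF+F^\flat+e,\qquad\|F^\flat\|_*^2\lesssim K^{-1},\qquad\|e\|_{L^2(E)}^2\lesssim\alpha.
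\end{equation}
A bounded dilate of each $T\in\TT$ leaves $\Omega$, so
\begin{equation}\label{density}
|E\cap T|\lesssim K\alpha|T|\qquad(T\in\TT).
\end{equation}

Fix a constant $A_0$ with $C_0\ll A_0\ll A_1$. For each $t$, consider the maximal dyadic intervals $I$ with $A_0I\times\{t\}\subset\Omega'$. Let $\CI(t)$ consist of those for which $4I\times\{t\}$ meets a tube of $\TT$. We often identify $I$ with $I\times\{t\}$.

We claim the following. If $T,T_*\in\TT$ have a common point $z$, if $W_{T_*}\le W_T$, and if $4I$ meets $T$, then
\begin{equation}\label{cross}
|I|\ge10C_0W_T\qquad\text{and}\qquad|I|\gtrsim W_{T_*}^2|\xi_T-\xi_{T_*}|.
\end{equation}
Indeed, the concentric tubes $T(z,\xi_T,c'A_1W_T)$ and $T(z,\xi_{T_*},W_{T_*})$ lie in $\Omega$. By the definition of $\CK$, their convex hull lies in $\Omega'$. This hull contains the horizontal interval of radius
\[
c''\big(A_1W_T+W_{T_*}^2|\xi_T-\xi_{T_*}|\big)
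\]
about each point of $T$, and \eqref{cross} follows from the maximality of $I$.

\subsection*{Local Fourier series}
Take a smooth Whitney partition of unity $\chi_I$, supported in $2I$, and bumps $\widetilde\chi_I$, supported in $3I$ and equal to $1$ on $2I$. Expand
\[
\chi_IF_{|I|}=\widetilde\chi_I\sum_{n\in\Z}c_{I,n}e^{i\xi_{I,n}x},\qquad\xi_{I,n}=\frac{2\pi n}{4|I|}.
\]
Lemma \ref{basic}(2), applied to the packets narrower than $I$ which meet $2I$, gives
\begin{equation}\label{thin}
\Big\|\sum_I\chi_I(F-F_{|I|})\Big\|_2^2\lesssim\int\sum_I\int_{2I}|F-F_{|I|}|^2dx\,dt\lesssim\int_{\Omega'}g(F)^2\lesssim K^{-1}.
\end{equation}
In particular,
\begin{equation}\label{parseval}
\int\sum_I|I|\sum_n|c_{I,n}|^2dt\lesssim1.
\end{equation}

For $W=|I|$ we have $F_W(z)=(2\pi)^{-1/2}\int Ue^{i(\xi x+p(\xi)t)}W\,d\xi$. Up to a Gaussian and a unimodular factor, $U$ is an entire function of $x/W-iW\xi$. By Cauchy's estimates, $|X^jU|$ is bounded by the average of $|U|$ over a unit disc in this variable. Integration by parts in $x$ therefore gives
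\begin{equation}\label{coeff}
|c_{I,n}|\lesssim\frac1{|I|}\int_{10I}\int_\R(1+|I||\xi-\xi_{I,n}|)^{-A}|U(x,t,\xi,|I|)|\,|I|\,d\xi\,dx.
\end{equation}
Since $\phi(\rho)$ is convex in $U$, Jensen's inequality yields
\begin{equation}\label{jensen}
|I|\sum_n\min(|c_{I,n}|^2,\beta)\lesssim\int_{10I}Q_{|I|}\,dx.
\end{equation}

\subsection*{Sorting the coefficients}
For $j\ge0$ put
\[
\beta_j^{1/2}=K^{-9}2^{-j}\lambda,\qquad\tau_j=K^42^{j/4}\beta_j^{1/2}.
\]
Let $\BA_j$ be the family given by Lemma \ref{atoms} for $\beta_j$, and put $\sigma_j=\sum_{T\in\BA_j}d_T\omega_T$. Then $\int\sigma_j\lesssim\beta_j^{-1/2}$. By \eqref{coeff}, there is a constant $C_1$ such that, if $|c_{I,n}|>C_1\beta_j^{1/2}$, then for every $y\in4I$
\begin{equation}\label{heavy}
|c_{I,n}|\lesssim\sum_{T'\in\BA_j,\ W_{T'}\ge|I|}d_{T'}\omega_{T'}(y)(1+|I||\xi_{I,n}-\xi_{T'}|)^{-A}.
\end{equation}

Let $j(I)$ be the least $j\ge0$ with $\inf_I\sigma_{j+1}>\tau_j$, and put $j(I)=\infty$ if there is none. For finite $j\le j(I)$, say that $c_{I,n}$ has \emph{class $j$} if $j$ is the least index with $|c_{I,n}|>C_1\beta_j^{1/2}$. Call the remaining coefficients \emph{light}. Let $F^{(j)}$ be the sum of the terms $\widetilde\chi_Ic_{I,n}e^{i\xi_{I,n}x}$ of class $j$. Let $F^{\circ}$ be the sum of the light terms and of the function in \eqref{thin}. On the tubes of $\TT$ we then have
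\[
F=F^\circ+\sum_{j\ge0}F^{(j)}.
\]
By \eqref{cross} and horizontal integration by parts, for $T\in\TT$,
\begin{equation}\label{aT}
|T|\,a_T(F^{(j)})\lesssim\int_T\ \sum_{I:\,y\in4I}\ \sum_{n\text{ of class }j}|c_{I,n}|(1+W_T|\xi_{I,n}-\xi_T|)^{-A}\,dy.
\end{equation}
We treat the resulting contributions to \eqref{expand} in four cases.

\subsection*{Light coefficients}
Let $Z_j$ be the union of the intervals with $j(I)=j$. These sets are disjoint and lie in $\Omega'$. By Chebyshev's inequality,
\[
\beta_j|Z_j|\lesssim\beta_j^{1/2}/\tau_j=K^{-4}2^{-j/4}.
\]
Light coefficients vanish when $j(I)=\infty$. Combining \eqref{thin}, \eqref{jensen}, Proposition \ref{light} and \eqref{classical}, we obtain
\[
\|F^\circ\|_2^2\lesssim K^{-1}+\sum_{j\ge0}\Big(\int_{Z_j}g(F)^2+K^{-1}2^{-j/16}\Big)\lesssim K^{-1}.
\]
By Lemma \ref{basic}(2), $\|\sum_T\Pi_TF^\circ\|_*^2\lesssim K^{-1}$.

\subsection*{Class zero}
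By \eqref{density}, \eqref{aT}, \eqref{count} and \eqref{parseval},
\[
\int_E\Big|\sum_T\Pi_TF^{(0)}\Big|\lesssim K\alpha\int\sum_I|I|\sum_{n\text{ of class }0}|c_{I,n}|\,dt\lesssim\frac{K\alpha}{\beta_0^{1/2}}=\frac{K^{10}\alpha}{\lambda}.
\]
This contribution is acceptable for \eqref{goal}.

\subsection*{Class $j\ge1$: tubes inside an exceptional set}
Put $Z_j'=\{\sigma_j>c_12^{-j/4}\lambda\}$, where $c_1$ is a small constant. If $I$ has coefficients of class $j\ge1$, then $j(I)\ge j$. So by \eqref{heavy} their absolute sum is
\[
\lesssim\inf_I\sigma_j\le\tau_{j-1}\lesssim\tau_j.
\]
Hence, by \eqref{aT}, the Cauchy--Schwarz inequality and \eqref{count},
\[
\sum_{T\subset Z_j'}a_T(F^{(j)})^2|T|\lesssim\tau_j^2|Z_j'|\lesssim\frac{\tau_j^22^{j/4}}{\lambda\beta_j^{1/2}}=K^{-1}2^{-j/4}.
\]
Thus $\sum_{j\ge1}\sum_{T\subset Z_j'}\Pi_TF^{(j)}$ is a Whitney sum for $\Omega$ with squared $*$-norm $O(K^{-1})$.

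\subsection*{Class $j\ge1$: the remaining tubes}
Fix $z\in E$. Among the tubes of $\TT$ which contain $z$ and are not contained in $Z_j'$, let $T_*$ be one of least width. Choose $y_*\in T_*\setminus Z_j'$.

Let $T$ be any of these tubes. Consider $y\in T\cap4I$ and $T'\in\BA_j$ with $W_{T'}\ge|I|$. The times of $y$ and $y_*$ differ by $O(W_T^2)$. Since both $T$ and $T_*$ contain $z$, the horizontal displacement between $y$ and $y_*$, measured in the frame moving with velocity $v(\xi_{T'})$, is
\[
\lesssim W_T+W_T^2|\xi_T-\xi_{T'}|+W_{T_*}^2|\xi_{T_*}-\xi_T|\lesssim W_{T'}(1+W_T|\xi_T-\xi_{T'}|).
\]
The second inequality is \eqref{cross}. Therefore
\[
\omega_{T'}(y)\lesssim\omega_{T'}(y_*)(1+W_T|\xi_T-\xi_{T'}|)^{10}.
\]
Insert \eqref{heavy} into \eqref{aT} and sum in $n$. This gives
\[
a_T(F^{(j)})\lesssim\sum_{T'\in\BA_j}d_{T'}\omega_{T'}(y_*)(1+W_T|\xi_T-\xi_{T'}|)^{-A}.
\]
Summing over $T\ni z$ by \eqref{count},
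\[
\Big|\sum_{T\not\subset Z_j'}\Pi_TF^{(j)}(z)\Big|\lesssim\sigma_j(y_*)\le c_12^{-j/4}\lambda.
\]
If $c_1$ is small enough, the sum of these terms over $j\ge1$ is at most $\lambda/4$.

\subsection*{Conclusion}
On $E$ we have written $F$ as the sum of four terms: a function bounded by $\lambda/4$; the class zero contribution; the error $e$; and a Whitney sum for $\Omega=\{m_k>K\alpha\}$. The last has directions $|\xi_T|\le R+2$ and squared $*$-norm $O(K^{-1})$. Its order is as high as we wish, provided that $F$ has high enough order. Applying $\mathcal S(\gamma,k)$ to it proves \eqref{goal}.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

\subsection{Proof of Theorem \ref{sets}}
Choose $k$ such that $\mathcal S(\gamma,k)$ holds. By approximation we may assume that $f$ has compact support. Normalise $\|f\|_2=1$.

Suppose first that $E$ is a finite union of unit discs, and that $f=0$ on $\{m_{k+1}>\alpha\}$. By a partition of unity and rotation invariance, it suffices to treat a multiplier $\psi\one_{\{P<0\}}$ or $\psi$, where $\psi$ is smooth and compactly supported in $\{|\zeta|<1/2\}$ or in the unit disc, respectively. Decompose it into the pieces
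\[
\psi(\zeta,\tau)\,\eta(W(\zeta-\xi))\,\Psi(W^2P),\qquad\xi\in W^{-1}\Z,
\]
where $W\ge2$ is dyadic and $\Psi\in C_c^\infty(-\infty,0)$, together with smooth pieces having $W=1$. By a limiting argument we may keep finitely many $W$.

By \eqref{symbols}, each piece has the form $\ell n_1+W^{-1}n_2$, where $n_1,n_2$ are uniformly smooth bumps in the variables $(a,b)$. Split the inverse Fourier transforms of $n_1,n_2$ by a smooth dyadic partition of unity in the tube coordinates. The piece then becomes a sum, over dyadic $d\ge1$, of multipliers $n^d_{\xi,W}$ whose kernels are supported in $T(0,\xi,CdW)$, and which satisfy
\[
|n^d_{\xi,W}|\lesssim d^{-A}(W^2|P|+W^{-1})(1+|a|+W^2|P|)^{-A}.
\]
These bounds are summable over $\xi$ and $W$, with sum $O(d^{-A})$.

Let $F^d$ be the result of applying $\sum_{\xi,W}n^d_{\xi,W}$ to $f$. Multiplying each term by the functions $\chi_T$ of the same width and direction writes $F^d$ as a sum of packets of any order. By Plancherel's theorem and the Sobolev embedding,
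\[
\|F^d\|_*+\sup_W\|F^d_W\|_2\lesssim d^{-A}.
\]

If the packet on $T$ is nonzero, then $T(z_T,\xi_T,CdW_T)$ contains a point where $m_{k+1}\le\alpha$. So $m_k$ has average $O(d^3\alpha)$ on $T$, and $T$ is not contained in $\Omega=\{m_k>Cd^3\alpha\}$. Thus \eqref{shallow} holds with $\Gamma=1$.

If $d^3\alpha$ is small, take $r\sim(d^3\alpha)^{-1/3}$. The packets of width much less than $r$ do not meet $E$, and may be discarded. Lemma \ref{reexpand} and $\mathcal S(\gamma,k)$ then give
\[
\|F^d\|_{L^{2,\infty}(E)}\lesssim d^{-A}(d^3\alpha)^{\gamma/2}.
\]
If $d^3\alpha\gtrsim1$, the same bound follows from the $L^2$ estimate. Since $L^{2,\infty}$ is normable, we may sum in $d$. This proves the theorem for such $E$.

Now let $E$ be measurable, and let $f=0$ on $\{\CK^{k+2}\one_E>\alpha\}$. Fix $i\ge0$. Let $\mathcal Q$ be a finite family of unit lattice squares, in each of which $E$ has density in $(2^{-i-1},2^{-i}]$ and $|Sf|$ exceeds $\lambda$ somewhere. For $m\ge1$, let $E_m$ be the union of the unit discs with integer centres within distance $2^m$ of these squares. Then $\one_{E_m}\lesssim2^i4^m\CK\one_E$, so the case already proved applies to $E_m$, with $C2^i4^m\alpha$ in place of $\alpha$. As $Sf$ is reproduced by convolution with a Schwartz function,
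\[
\lambda\,\#\mathcal Q\lesssim\sum_m2^{-10m}\int_{E_m}|Sf|\lesssim\sum_m2^{-10m}(2^i4^m\alpha)^{\gamma/2}(4^m\#\mathcal Q)^{1/2}.
\]
These squares therefore contribute at most $2^{-i}\#\mathcal Q\lesssim2^{-i(1-\gamma)}\alpha^\gamma\lambda^{-2}$ to the measure of $\{z\in E:|Sf(z)|>\lambda\}$. Summing over $i$ completes the proof, with $k+2$ iterates.\qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{oneweight}}
Take $\gamma=(s+1)/(2s)$, so that $s\gamma>1$, and let $k$ be as in Theorem \ref{sets}. Put $V=(\CK^kw^s)^{1/s}$ and
\[
E_n=\{2^n<w\le2^{n+1}\},\qquad f_m=f\one_{\{2^m<V\le2^{m+1}\}}.
\]
The operator $\CK$ is monotone and positively homogeneous, so $\CK^k\one_{E_n}\le2^{(m+1-n)s}$ wherever $f_m\ne0$. Theorem \ref{sets} and Plancherel's theorem give
\[
\|Sf_m\|_{L^{2,\infty}(E_n)}^2\lesssim\min(1,2^{-(n-m)s\gamma})\|f_m\|_2^2.
\]
Choose $\delta>0$ with $2\delta<\min(1,s\gamma-1)$. Then
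\begin{align*}
w(\{|Sf|>\lambda\})&\lesssim\sum_{n,m}2^n\big|\{z\in E_n:|Sf_m(z)|>c\lambda2^{-\delta|n-m|}\}\big|\\
&\lesssim\lambda^{-2}\sum_m2^m\|f_m\|_2^2,
\end{align*}
which is \eqref{mainineq}.

If $\CK w\lesssim w$, then $w$ satisfies the $A_1$ condition uniformly on all rectangles. It therefore satisfies a reverse H\"older inequality on all rectangles, with some exponent $s>1$. Hence $\CK w^s\lesssim(\CK w)^s\lesssim w^s$, and so $(\CK^kw^s)^{1/s}\lesssim w$. Dilation and modulation now give Corollary \ref{oneweight}.\qed

\subsection{Comparison of the maximal operators}
The first inequality in \eqref{between} follows by taking $R_1=R_2$. The second follows by writing the average over the longer rectangle as an average over its long chords.

Let $w$ be radial, and suppose that its averages over $R_1$ and $R_2$ exceed $\kappa$. Then $\CN w>\kappa$ on the annulus swept out by $R_1\cup R_2$. If $B=-B$, the supremum of $\big||c+y|^2-|c|^2\big|$ over $y\in B$ is comparable to $\sup_B|c\cdot y|+\sup_B|y|^2$. The latter is unchanged on passing to the convex hull. So the radii of points of the hull lie in a bounded dilate of the interval of radii of the annulus. Averaging over thin radial rectangles gives $\CK w\lesssim\CN^2w$.

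Finally, we indicate why iteration is needed; this is not used above. After dyadic pigeonholing, \cite[Theorem 1.3]{CGKOZZ} provides an extension function $u$ of a density $h$ on an arc of the circle, and a union $E\subset B(0,R)$ of unit discs, such that
\[
\|u\|_{L^{2,\infty}(E)}^2\gtrsim R^{c}\,\Lambda\,\|h\|_2^2.
\]
Here $c>0$ and $\Lambda=\sup_\ell|E\cap\ell|\gtrsim1$. In the standard way, $u$ is reproduced on $B(0,R)$ by applying $S$ to a truncation $f$ of $u$ to a region at distance $\sim R$ from that disc, with $\|f\|_2^2\lesssim R\|h\|_2^2$. On this region $\CX\one_E\lesssim\Lambda/R$. Thus \eqref{mainineq} with $k=1$ would force $c\le1-1/s$, even with $\CX$ in place of $\CK$.

\end{document}
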